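\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Cub}{C_{ub}}
\DeclareMathOperator{\Homeo}{Homeo}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Saddles, trapping sets, and amenability]{Saddles, trapping sets, and
non-amenable groups of measure preserving homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the measure preserving homeomorphisms of a compact connected
manifold form an amenable group in the compact-open topology: this happens only
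in dimension at most one. The corresponding group for the Hilbert cube is not
amenable either, and neither is the group of Hamiltonian diffeomorphisms of any
symplectic manifold of positive dimension. These non-amenable groups even act
topologically freely on their Furstenberg boundaries. The main tool is a
minimax comparison between two saddles, which is monotone under a whole open
subset of the group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu$ be a Radon measure of full support and without atoms on a manifold
$M$. The subject of this paper is the question of whether the group
$\Homeo(M,\mu)$ of homeomorphisms preserving $\mu$ is amenable in the
compact-open topology. When $M$ is closed, the action on $M$ gives no
obstruction, since it preserves $\mu$. We know of no previous answer even for
the three-sphere or the three-dimensional cube. The neighbouring results point
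in different directions:
\begin{itemize}
\item the group of all measure preserving transformations is extremely amenable
in the weak topology, by Giordano and Pestov \cite{GP};
\item the homeomorphisms of $\{0,1\}^{\N}$ preserving the uniform product
measure form an amenable group, as the permutations of cylinder sets make up a
dense locally finite subgroup, and Lax \cite{Lax} showed that volume preserving
homeomorphisms of a cube can also be uniformly approximated by permutations of
small cubes;
\item Pestov \cite{Pes} proved that $\Homeo_+([0,1])$ is extremely amenable,
while Uspenskij \cite{Usp} used maximal chains of closed sets to show that the
universal minimal flow of a homeomorphism group can be larger than the
underlying manifold;
\item there are non-trivial $C^0$-continuous homogeneous quasimorphisms on
groups of Hamiltonian diffeomorphisms of surfaces and balls \cite{EPP,CHMSS},
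which rules out amenability of these groups by the usual averaging argument.
\end{itemize}
We prove that the answer is negative in every dimension greater than one, and
also for the Hilbert cube. The obstruction is local and elementary. It needs
neither quasimorphisms nor assumptions on the topology of $M$, and it applies
equally to the Hamiltonian diffeomorphisms of an arbitrary symplectic manifold.
Here is how the argument is arranged.

Section \ref{prelim sec} fixes terminology and lists the published theorems
that we use. In Section \ref{trap sec} we consider a subset $A$ of a
topological group which is mapped into itself by all elements of a non-empty
open set. The characteristic function of $A$ need not be continuous.
Nonetheless, we show that an invariant mean cannot distinguish $A$ from its
translates by an open subgroup (Proposition \ref{trap prop}).

In Section \ref{saddle sec} we build such a set from a transformation with two
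saddles, by comparing the minimax values of a function near the two. An element
that interchanges the saddles takes the set to its complement, and this gives a
criterion for non-amenability (Theorem \ref{criterion}). Two familiar ideas
enter here. One is the stability of a saddle under sequences of $C^0$-small
perturbations, as in the theory of covering relations \cite{ZG}. The other is
that the monotonicity of crossings can stand in for continuity, as in Schramm
and Smirnov's treatment of percolation \cite{SS}.

Section \ref{main sec} contains the applications (Theorem \ref{main} and
Corollary \ref{main cor}). Finally, in Section \ref{boundary sec} we combine
them with a theorem of Le Boudec and Matte Bon to show that the groups in
question act topologically freely on their Furstenberg boundaries, and have no
non-trivial amenable normal subgroups (Theorem \ref{free}).

\section{Conventions and background}\label{prelim sec}

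Throughout, $G$ is a topological group with identity $e$. It acts on the space
$\ell^\infty(G)$ of all bounded real functions on $G$ by
$$
(\gamma_hF)(g):=F(h^{-1}g).
$$
We write $\Cub(G)$ for the invariant subspace of those $F$ for which
$h\mapsto\gamma_hF$ is norm continuous. A \emph{mean} is a positive unital
linear functional on $\Cub(G)$.

\begin{definition}
A subgroup $H$ is \emph{relatively amenable} in $G$ if there is an
$H$-invariant mean on $\Cub(G)$. The group $G$ is \emph{amenable} if it is
relatively amenable in itself.
\end{definition}

Amenability is equivalent to the existence of an invariant Radon probability
measure for every continuous action on a non-empty compact Hausdorff space; see
\cite{GH} for a survey. The term `relatively amenable' comes from Caprace and
Monod's work on locally compact groups \cite{CM}.

\begin{remark}\label{rel rem}
Unlike amenability, relative amenability in $G$ passes to subgroups. Moreover,
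suppose that $H\leq G$ is amenable for some group topology that makes the
inclusion continuous. Restriction of functions is then an $H$-equivariant
positive unital map $\Cub(G)\to\Cub(H)$, so $H$ is relatively amenable in $G$.
\end{remark}

Manifolds are non-empty and second countable, and may have boundary. The
\emph{Hilbert cube} is $[0,1]^{\N}$. If $X$ is a manifold or the Hilbert cube,
we give subgroups of $\Homeo(X)$ the compact-open topology, for which they are
topological groups acting continuously on $X$ \cite{Are}. If $G\leq\Homeo(X)$
and $U\subseteq X$ is open, $G_U$ denotes the subgroup of elements that fix
$X\setminus U$ pointwise. Commutators are written $[g,h]:=ghg^{-1}h^{-1}$.

A Radon measure is \emph{good} if it has no atoms and is positive on non-empty
open sets. The first part of the next theorem is due to Oxtoby and Ulam
\cite{OU}, and the second to Oxtoby and Prasad \cite{OP}.

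\begin{theorem}\label{ou}\leavevmode
\begin{enumerate}[(i)]
\item A good probability measure on $[0,1]^d$ that vanishes on the boundary is
the image of Lebesgue measure under a homeomorphism of $[0,1]^d$.
\item A good probability measure on the Hilbert cube is the image of the
product Lebesgue measure under a homeomorphism of the Hilbert cube. \qed
\end{enumerate}
\end{theorem}

The remaining two theorems are needed only in Section \ref{boundary sec}. A
\emph{$G$-boundary} is a minimal compact $G$-space on which the orbit closure
of every Radon probability measure contains a point mass. The following facts
go back to Furstenberg; for general topological groups see
\cite[Chapter III]{Gla}.

\begin{theorem}\label{furst}
There is a $G$-boundary $\partial_FG$, the \emph{Furstenberg boundary}, that
maps continuously and equivariantly onto every $G$-boundary. Every non-empty
compact convex subset of a locally convex space with a continuous affine
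$G$-action contains a $G$-boundary. \qed
\end{theorem}

A subgroup $H\leq G$ is \emph{confined} if some finite subset of
$G\setminus\{e\}$ meets every conjugate of $H$. We will use the commutator
lemma of Le Boudec and Matte Bon \cite{LM}.

\begin{theorem}\label{lbmb}
Let $G$ be a group of homeomorphisms of a Hausdorff space, and let $H$ be a
confined subgroup. Then $H$ contains $[G_U,G_U]$ for some non-empty open set
$U$. \qed
\end{theorem}

\section{Trapping sets}\label{trap sec}

Let $H\leq G$, and let $m$ be an $H$-invariant mean. For $F\in\ell^\infty(G)$
put
$$
\|F\|_m:=\inf\{m(\psi)\mid \psi\in\Cub(G),\ |F|\leq\psi\}.
$$
This is an $H$-invariant seminorm on $\ell^\infty(G)$, and $\|F\|_m=1$ whenever
$|F|$ is constantly equal to one.

\begin{proposition}\label{trap prop}
Let $A\subseteq G$ be any subset, and let $W\subseteq G$ be an open set such
that $WA\subseteq A$ and $W\cap H\neq\varnothing$. Then
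$$
H_A:=\{h\in H\mid \|1_{hA}-1_A\|_m=0\}
$$
is an open subgroup of $H$. In particular, it contains the identity component
of $H$.
\end{proposition}

\begin{proof}
The set $H_A$ is a subgroup because the seminorm is invariant. It therefore
suffices to show that $H_A$ contains $W\cap H$. We may assume that $A\neq G$.

Fix $s\in W\cap H$. As $Ws^{-1}$ is a neighbourhood of $e$, the
Birkhoff--Kakutani construction gives a continuous right-invariant pseudometric
$d$ on $G$ such that $d(u,e)<1$ implies $us\in W$. Define
$$
\psi(g):=\min\{1,d(g,G\setminus A)\}.
$$
Then $|\psi(ug)-\psi(g)|\leq d(u,e)$ for all $u,g\in G$, so $\psi\in\Cub(G)$.
Clearly $\psi$ vanishes outside $A$. If $g=sa$ with $a\in A$, and $d(g',g)<1$,
then $u:=g'g^{-1}$ satisfies $us\in W$, whence $g'=usa\in A$. Thus $\psi(g)=1$.
We have shown that
$$
1_{sA}\leq\psi\leq 1_A.
$$
Translate the first inequality by $s^{-1}$ and the second by $s$ to get
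$$
0\leq 1_A-1_{sA}\leq\gamma_{s^{-1}}\psi-\gamma_s\psi.
$$
The right hand side lies in $\Cub(G)$ and has mean zero, so $s\in H_A$.
\end{proof}

\begin{corollary}\label{trap cor}
Let $H\leq G$ and $A\subseteq G$. Suppose that $WA\subseteq A$ for some open set
$W$ meeting $H$, and that $tA=G\setminus A$ for some $t$ in the identity
component of $H$. Then $H$ is not relatively amenable in $G$.
\end{corollary}

\begin{proof}
If $m$ were an $H$-invariant mean, Proposition \ref{trap prop} would give
$\|1_{tA}-1_A\|_m=0$. However, $|1_{tA}-1_A|$ is constantly equal to one.
\end{proof}

\section{Saddles and minimax values}\label{saddle sec}

In this section $G$ acts continuously on a second countable, locally compact
Hausdorff space $X$. For a continuous function $f\colon X\to\R$ and $g\in G$ we
write $gf:=f\circ g^{-1}$.

\begin{definition}\label{pers def}
A non-empty compact set $B\subseteq X$ is \emph{persistent} for $s\in G$ if
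there is an open neighbourhood $W_0$ of $s$ with the following property: for
every $n\geq1$ and all $h_1,\dots,h_n\in W_0$, there are $x_0,\dots,x_n\in B$
such that $x_i=h_ix_{i-1}$ for $1\leq i\leq n$.
\end{definition}

Our goal in this section is the following criterion.

\begin{theorem}\label{criterion}
Let $H\leq G$, let $s\in H$, and let $B$ be persistent for $s$. Suppose that
there is an element $t$ of the identity component of $H$ such that:
\begin{enumerate}[(i)]
\item $tst^{-1}=s^{-1}$;
\item $t^2$ fixes $B$ pointwise;
\item $tB\cap B=\varnothing$.
\end{enumerate}
Then $H$ is not relatively amenable in $G$. In particular, $G$ is not amenable.
\end{theorem}

We first show that saddles supply persistent sets. This is a version of a
standard fact about covering relations (compare \cite{ZG}). We include a proof
as we want to allow an arbitrary compact factor, which the perturbations need
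not respect.

\begin{lemma}\label{saddle lem}
Suppose that an open subset of $X$ is identified with $O\times Y$, where $O$ is
an open neighbourhood of zero in $\R^k\times\R^l$ and $Y$ is non-empty and
compact. Let $s\in G$ satisfy
$$
s(p,q,y)=(Lp,L'q,y)
$$
for all $y\in Y$ and all $(p,q)$ near zero, where $L$ and $L'$ are linear, $L$
is invertible, and $\|L^{-1}\|,\|L'\|\leq\lambda<1$. Then
$$
B:=\{(p,q,y)\mid |p|\leq r,\ |q|\leq r,\ y\in Y\}
$$
is persistent for $s$ for all sufficiently small $r>0$. The cases $k=0$ and
$l=0$ are allowed.
\end{lemma}

\begin{proof}
Take $r$ so small that the formula for $s$ holds on $B$. Write $P$, $Q$ and $R$
for the three coordinate projections of $O\times Y$. Let $W_0$ consist of those
$h\in G$ for which $hB\subseteq O\times Y$ and
$$
|P(x)-L^{-1}P(hx)|<(1-\lambda)r\quad\text{and}\quad |Q(hx)|<r
\quad\text{for all } x\in B.
$$
This set contains $s$, and it is open because $B$ is compact.

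Fix $h_1,\dots,h_n\in W_0$ and $y_0\in Y$, and let $E$ be the closed ball of
radius $r$ in $\R^k$. Given $(p_0,\dots,p_{n-1})\in E^n$, set $p_n:=0$, and
define recursively
$$
x_0:=(p_0,0,y_0),\qquad
x_i:=\big(p_i,\,Q(h_ix_{i-1}),\,R(h_ix_{i-1})\big).
$$
By induction, these points are well-defined, lie in $B$, and depend
continuously on $(p_0,\dots,p_{n-1})$. Now put
$$
p'_{i-1}:=\big(p_{i-1}-L^{-1}P(h_ix_{i-1})\big)+L^{-1}p_i
\qquad(1\leq i\leq n).
$$
Then $|p'_{i-1}|\leq(1-\lambda)r+\lambda r=r$, so we have defined a continuous
map from $E^n$ to itself. Brouwer's theorem gives a fixed point. At a fixed
point we have $P(h_ix_{i-1})=p_i$, and therefore $x_i=h_ix_{i-1}$, for every
$i$.
\end{proof}

The next lemma constructs the comparison that we need.

\begin{lemma}\label{minimax lem}
Under the hypotheses of Theorem \ref{criterion}, there are an open
neighbourhood $W$ of $s$ in $G$ and a function $D\colon C(X,\R)\to\R$ such that
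for all $f,f'\in C(X,\R)$:
\begin{enumerate}[(a)]
\item $D(hf)\geq D(f)$ for all $h\in W$;
\item $D(tf)=-D(f)$;
\item $|D(f)-D(f')|\leq2\sup_X|f-f'|$;
\item if $f'$ equals $0$ on $B$ and $1$ on $tB$, then $D(f+cf')=D(f)+c$ for all
$c\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_0$ be as in Definition \ref{pers def}. Let $\mathcal F$ be the smallest
family of subsets of $X$ that contains $B$ and is closed under the operations
$$
C\mapsto B\cap hC\qquad(h\in W_0).
$$
The result of applying the operations for $h_1,\dots,h_n$ successively to $B$
is the set of last terms $x_n$ of sequences as in Definition \ref{pers def}.
Hence all members of $\mathcal F$ are non-empty compact subsets of $B$, and we
may define a real number
$$
v(f):=\inf_{C\in\mathcal F}\ \max_{x\in C}f(x).
$$
It depends only on $f|_B$, is $1$-Lipschitz for the supremum norm, and
satisfies $v(f+c)=v(f)+c$ for constants $c$. For $h\in W_0$ and
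$C\in\mathcal F$ we have
$$
v(hf)\leq\max_{x\in B\cap hC}f(h^{-1}x)\leq\max_{x\in C}f(x),
$$
and so
\begin{equation}\label{mono}
v(hf)\leq v(f)\quad\text{for all }h\in W_0.
\end{equation}

Define
$$
D(f):=v(t^{-1}f)-v(f),\qquad W:=W_0\cap tW_0^{-1}t^{-1}.
$$
The set $W$ is open, and it contains $s$ by hypothesis (i). If $h\in W$, then
$t^{-1}h^{-1}t\in W_0$, so line \eqref{mono} gives
$$
v(t^{-1}f)=v\big((t^{-1}h^{-1}t)(t^{-1}hf)\big)\leq v(t^{-1}hf).
$$
Together with $v(hf)\leq v(f)$, this proves (a). By hypothesis (ii), the maps
$t$ and $t^{-1}$ agree on $B$. Hence $v(tf)=v(t^{-1}f)$, and
$$
D(tf)=v(f)-v(tf)=-D(f),
$$
which is (b). Parts (c) and (d) follow from the properties of $v$ listed above.
\end{proof}

We would now like to take $A=\{g\mid D(gf)>0\}$ for a fixed function $f$. This
fails because $D(gf)$ may be zero, and the rest of the proof deals with such
ties.

\begin{proof}[Proof of Theorem \ref{criterion}]
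Choose continuous functions $f_n\colon X\to[0,1]$, $n\in\N$, such that for any
two disjoint compact sets $K_0,K_1\subseteq X$, some $f_n$ equals $0$ on $K_0$
and $1$ on $K_1$. To get these, fix a countable base of relatively compact open
sets, and apply Urysohn's lemma to all ordered pairs of finite unions of basic
sets with disjoint closures. Give $\Omega:=[0,1]^{\N}$ the product Lebesgue
measure, and for $\omega\in\Omega$ put
$$
f_\omega:=\sum_{n}2^{-n}\omega_nf_n.
$$

Let $W$ and $D$ be as in Lemma \ref{minimax lem}, and fix $g\in G$. The
function $\omega\mapsto D(gf_\omega)$ is continuous by (c). By hypothesis
(iii), there is an $n$ such that $f_n$ equals $0$ on $g^{-1}B$ and $1$ on
$g^{-1}tB$. Then $gf_n$ equals $0$ on $B$ and $1$ on $tB$. By (d), if all other
coordinates are held fixed, $D(gf_\omega)$ is a strictly increasing function of
$\omega_n$. Fubini's theorem thus shows that
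\begin{equation}\label{no ties}
\text{for each }g\in G,\quad D(gf_\omega)\neq0\ \text{ for almost every }\omega.
\end{equation}

Let $\mathcal U$ be an ultrafilter on the set $\Omega$ that contains all conull
sets, and define
$$
A:=\big\{g\in G\mid \{\omega\mid D(gf_\omega)>0\}\in\mathcal U\big\}.
$$
Part (a) gives $WA\subseteq A$. By part (b), we have $tg\in A$ if and only if
$\{\omega\mid D(gf_\omega)<0\}$ belongs to $\mathcal U$. By line
\eqref{no ties}, this holds if and only if $g\notin A$. Hence
$tA=G\setminus A$. Since $s\in W\cap H$, Corollary \ref{trap cor} applies.
\end{proof}

\section{Can a group of measure preserving homeomorphisms be amenable?}
\label{main sec}

Here is our main result.

\begin{theorem}\label{main}
Let $X$ and $G_0\leq\Homeo(X)$ be one of the following.
\begin{enumerate}[(i)]
\item $X$ is a topological manifold of dimension at least two, or the Hilbert
cube, with a good measure $\mu$. The group $G_0$ consists of the endpoints of
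compactly supported $\mu$-preserving isotopies starting at the identity.
\item $X$ is a smooth manifold of dimension at least two with a volume form.
The group $G_0$ is generated by the flows of divergence-free vector fields
compactly supported in open coordinate balls.
\item $X$ is a symplectic manifold of positive dimension. The group $G_0$
consists of the Hamiltonian diffeomorphisms generated by Hamiltonians compactly
supported in the interior.
\item $X$ is a contact manifold of dimension at least three. The group $G_0$ is
generated by the flows of contact vector fields compactly supported in the
interior.
\end{enumerate}
Then no group $G$ with $G_0\leq G\leq\Homeo(X)$ is amenable in the compact-open
topology, or in any finer group topology.
\end{theorem}

\begin{corollary}\label{main cor}
Let $\mu$ be a good measure on a compact connected manifold $M$. The following
are equivalent:
\begin{enumerate}[(i)]
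\item $\Homeo(M,\mu)$ is amenable;
\item the identity component of $\Homeo(M,\mu)$ is amenable;
\item $\dim M\leq1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each of (i) and (ii) implies (iii) by Theorem \ref{main}. If $\dim M=1$, then
parametrizing $M$ by $\mu$ identifies $\Homeo(M,\mu)$ with the isometry group
of an interval or a circle, which is compact. The case $\dim M=0$ is trivial.
\end{proof}

We treat the four cases of Theorem \ref{main} together. Let $O$ be an open ball
about zero in $\R^d$, where $d\geq2$. A \emph{classical family} on $O$ is one
of the following three sets of smooth vector fields: the divergence-free
fields; for $d=2n$, the Hamiltonian fields for $\sum dx_i\wedge dy_i$; or, for
$d=2n+1$, the contact fields for the kernel of
$dz+\sum(x_i\,dy_i-y_i\,dx_i)$. In the last two cases, $x_1$ and $y_1$ are the
first two coordinates.

\begin{definition}\label{flex def}
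Let $X$ be a manifold or the Hilbert cube. A group $G\leq\Homeo(X)$ is
\emph{flexible} if every non-empty open subset of $X$ contains an open set
identified with $O\times Y$, with $O$ as above and $Y$ non-empty and compact,
for which the following holds. There is a classical family on $O$ such that,
whenever $(\phi_\theta)$ is the flow of a compactly supported member of the
family, $G$ contains the maps $\phi_\theta\times\mathrm{id}_Y$, extended by the
identity.
\end{definition}

\begin{lemma}\label{flex lem}
All the groups $G$ in Theorem \ref{main} are flexible.
\end{lemma}

\begin{proof}
Flexibility passes to larger groups, so it is enough to consider $G_0$. In
cases (ii), (iii) and (iv), take $Y$ to be a point and use local coordinates in
which the structure is standard. These exist by integration in one variable in
case (ii), and by Darboux's theorem in the other two cases.

In case (i), suppose first that $X$ is a $d$-manifold. In a chart inside the
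given open set, all but countably many members of a family of concentric cubes
have $\mu$-null boundary. By Theorem \ref{ou}, such a cube has coordinates in
which $\mu$ is a multiple of Lebesgue measure. Take $O$ to be a ball in its
interior, take $Y$ to be a point, and use divergence-free fields.

If $X$ is the Hilbert cube, Theorem \ref{ou} lets us assume that $\mu$ is the
product measure. Every non-empty open set contains a set $O\times Y$, where $O$
is a ball in $(0,1)^d$ for some $d\geq2$, and $Y$ is the product of the
remaining factors. We again use divergence-free fields.
\end{proof}

\begin{lemma}\label{flow lem}
Fix a classical family on $O$. Let $O'$ be the concentric open ball of half the
radius, and let $r_\theta$ be rotation through $\theta$ in the first two
coordinates.
\begin{enumerate}[(i)]
\item The family has a compactly supported member whose flow agrees with
$(r_\theta)$ on $O'$.
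\item For every open ball $N\subseteq O$, the family has a member compactly
supported in $N$ whose time-one map has the form $(p,q)\mapsto(Lp,L'q)$, with
$\|L^{-1}\|,\|L'\|<1$, near the origin of some chart in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fields of all three kinds can be cut off on a ball. In the Hamiltonian and
contact cases, multiply the Hamiltonian by a bump function $\chi$. In the
divergence-free case, the contraction of the field with the volume form equals
$d\beta$ for some $(d-2)$-form $\beta$, and we replace $d\beta$ by
$d(\chi\beta)$.

The generator of $(r_\theta)$ belongs to each of the three families. Cutting it
off outside a neighbourhood of the closure of $O'$ gives (i). For (ii), use
standard coordinates centred at a point of $N$; these are obtained by
translation, or by Darboux's theorem in the contact case. According to the
family, cut off the field
$$
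(d-1)x_1\partial_{x_1}-\sum_{i\geq2}x_i\partial_{x_i},\qquad
\sum_i(x_i\partial_{x_i}-y_i\partial_{y_i}),
$$
or
$$
2z\partial_z+\sum_i(x_i\partial_{x_i}+y_i\partial_{y_i}).
$$
Near the origin, the time-one map is linear and diagonal, with positive entries
different from one.
\end{proof}

\begin{proposition}\label{local prop}
Let $G\leq\Homeo(X)$ be flexible, and let $U\subseteq X$ be non-empty and open.
Then $[G_U,G_U]$ is not relatively amenable in $G$.
\end{proposition}

\begin{proof}
Write $H:=[G_U,G_U]$. Flexibility gives an element $b\neq e$ of $G_U$. Choose a
non-empty open set $U'\subseteq U$ with $bU'\cap U'=\varnothing$, and choose
$O\times Y\subseteq U'$ as in Definition \ref{flex def}. Let $N\subseteq O'$ be
a small ball such that $r_\pi N\cap N=\varnothing$. Let $(t_\theta)$ and $a$ be
the flow and the time-one map from the two parts of Lemma \ref{flow lem},
regarded as elements of $G_{U'}$. Put
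$$
t:=[t_\pi,b],\qquad s:=[a,t].
$$
Both elements belong to $H$. The path $\theta\mapsto[t_\theta,b]$ joins $e$ to
$t$ in $H$, so $t$ lies in the identity component of $H$.

The element $bt_\pi^{-1}b^{-1}$ fixes $U'$ pointwise. Therefore $t$ agrees with
$r_\pi\times\mathrm{id}_Y$ on $O'\times Y$. It follows that $t^2$ fixes
$O'\times Y$ pointwise, and so commutes with $a$. Hence
$$
tst^{-1}=(tat^{-1})(t^2a^{-1}t^{-2})=tat^{-1}a^{-1}=s^{-1}.
$$
Moreover, $ta^{-1}t^{-1}$ is supported in $r_\pi N\times Y$, so $s$ agrees with
$a$ on $N\times Y$. Lemma \ref{saddle lem} now gives a set
$B\subseteq N\times Y$ that is persistent for $s$. This set is fixed pointwise
by $t^2$, and it is disjoint from $tB\subseteq r_\pi N\times Y$. Thus Theorem
\ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{flex lem} and Proposition \ref{local prop}, the group $G$ has a
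subgroup that is not relatively amenable in $G$. Hence $G$ is not amenable in
the compact-open topology. The statement about finer topologies follows from
Remark \ref{rel rem}.
\end{proof}

\begin{remark}
The group $\Homeo_+([0,1])$ has many elements with persistent sets, and yet it
is amenable \cite{Pes}. What it lacks is the element $t$ of Theorem
\ref{criterion}: an increasing map cannot interchange two points. For the
measure preserving homeomorphisms of the Cantor set, the criterion fails
because the identity component is trivial.
\end{remark}

\begin{remark}
The argument uses continuity of the action on $X$. It therefore covers all the
$C^k$ topologies, but gives no information about the Hofer topology on a group
of Hamiltonian diffeomorphisms.
\end{remark}

\section{Furstenberg boundaries}\label{boundary sec}

A topological group is amenable exactly when its Furstenberg boundary is a
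point. We finish by showing that flexible groups are at the opposite extreme.
For a discrete group, the property in part (iii) below is equivalent to
$C^*$-simplicity, by a theorem of Kalantar and Kennedy \cite{KK}. The deduction
through confined subgroups follows Le Boudec and Matte Bon's argument for
discrete groups \cite{LM0,LM}, with Proposition \ref{local prop} as the new
input.

\begin{theorem}\label{free}
Let $G$ be a flexible group, for example one of the groups in Theorem
\ref{main}, with the compact-open topology. Then the following hold:
\begin{enumerate}[(i)]
\item no confined subgroup of $G$ is relatively amenable in $G$;
\item $G$ has no non-trivial amenable normal subgroup;
\item the action on $\partial_FG$ is topologically free, that is, the fixed
point set of each $g\neq e$ has empty interior.
\end{enumerate}
\end{theorem}

\begin{proof}
A confined subgroup contains some $[G_U,G_U]$ by Theorem \ref{lbmb}, so (i)
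follows from Proposition \ref{local prop}. A non-trivial normal subgroup is
confined, so (ii) follows from (i) and Remark \ref{rel rem}.

For (iii), note that the means on $\Cub(G)$ form a weak-$*$ compact convex set
on which $G$ acts continuously and affinely. Theorem \ref{furst} gives an
equivariant map from $\partial_FG$ to this set. Consequently, the stabilizer of
each point of $\partial_FG$ is relatively amenable in $G$.

Suppose that $g\neq e$ fixes a non-empty open set $V\subseteq\partial_FG$
pointwise. By minimality and compactness, finitely many translates
$g_1V,\dots,g_nV$ cover $\partial_FG$. Every point stabilizer then meets the
finite set
$$
\{g_1gg_1^{-1},\dots,g_ngg_n^{-1}\}\subseteq G\setminus\{e\}.
$$
As conjugates of point stabilizers are again point stabilizers, each of them is
confined. This contradicts (i).
\end{proof}

\end{document}
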